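\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Exp}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\veee}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\vphi}{\varphi}
\newcommand{\bc}{\beta_{\rm c}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\tJ}{\tilde J}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}

\title{The infrared bound without reflection positivity\\
and mean-field behavior of the $\vphi^4$ and Ising models above four dimensions}
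\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using the FKG inequality conditionally on a mirror plane, we prove an averaged
infrared bound, with the optimal exponent, for one-component ferromagnets on
$\Zd$, $d\ge3$, whose coupling is summable and symmetric under the coordinate
reflections. We assume neither reflection positivity nor a small parameter.
An $L^2$ version of the bound gives the bubble condition in all dimensions
$d>4$. In those dimensions, the Ising model and the $\vphi^4$ model with any
strength of nonlinearity therefore have the mean-field susceptibility exponent
and Gaussian scaling limits, for every such coupling. If the coupling is also
a nonincreasing function of the distance and has finite variance, then the
critical two-point function is comparable to $|x|^{2-d}$.
\end{abstract}

\tableofcontents

\section{Introduction and the main results}
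In dimensions $d>4$, the $\vphi^4$ and Ising models are expected to show
mean-field critical behavior, whatever the strength of nonlinearity and whatever
the details of the ferromagnetic coupling. Much of this expectation was reduced
in the 1980s to one estimate on the two-point function. If the critical
two-point function is square-summable (the bubble condition), then several
critical exponents take their mean-field values \cite{a82,abf87,af86,ag83}.
The natural source of this estimate is the infrared bound, which says that the
two-point function is no more singular than the Green function of random walk.

The infrared bound has been proved in two regimes. The first is that of
reflection-positive couplings \cite{fils78,fss76}. It includes the
nearest-neighbor model, for which triviality is known in dimensions $d>4$
\cite{a82,f82} and $d=4$ \cite{ad21}, and for which the critical two-point
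function is comparable to $|x|^{2-d}$ when $d>4$ \cite{dp25,s82}. However,
reflection positivity is a rigid algebraic property. The criterion of
\cite{fils78} requires the couplings across a plane to form a positive
semidefinite matrix, and this fails for every coupling of finite range $R\ge3$.

The second regime is perturbative. The lace expansion applies to the Ising model
when the dimension or the range is large \cite{hhs08,s07,s22}. Sakai
\cite{s15} extended it to the $\vphi^4$ model with a general symmetric
short-range coupling, and obtained the asymptotics $C|x|^{2-d}$ for $d>4$ when
the nonlinearity is weak (see \cite{bhh21} for another expansion). The recent
random-walk method of Duminil-Copin, Markar, Panis and Slade \cite{dmps26} also
dispenses with reflection positivity, and also needs a small parameter. These
results do not cover, for instance, the Ising model on $\mZ^5$ with equal
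couplings between all pairs of spins at distance at most $3$.

In this paper, we remove both restrictions. The usual proof of reflection
positivity through a plane of sites uses the conditional independence of the two
half-spaces, given the spins in the plane. This independence is lost when bonds
jump over the plane. However, the conditional measure is still reflection
symmetric, and it still satisfies the FKG inequality. Hence reflection
positivity survives for increasing functions. We show that this one-sided
positivity is enough to prove the infrared bound in $L^1$ and $L^2$ averaged
forms, and therefore the bubble condition for all $d>4$.

We first define the models and then state the results.

\subsection{The models}
Throughout the paper, the coupling $J:\Zd\to[0,\infty)$ has the following
properties:
\begin{enumerate}[(J1)]
\item $J(o)=0$ and $\hat J\equiv\sum_xJ(x)<\infty$;
\item $J(x)$ does not change when one coordinate of $x$ changes its sign;
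\item the support of $J$ spans $\mR^d$.
\end{enumerate}
Every nonzero summable $\Zd$-symmetric coupling qualifies, and so do
anisotropic ones. Let $\rho\ne\delta_0$ be an even probability measure on $\mR$
with $\int e^{at^2}\rho({\rm d}t)<\infty$ for all $a$. For a finite
$\Lambda\subset\Zd$ and $\beta\ge0$, we write $\Exp{\cdot}_{\beta,\Lambda}$ for
the expectation under the probability measure proportional to
\begin{align}
\exp\bigg(\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\vphi_x\vphi_y\bigg)
 \prod_{x\in\Lambda}\rho({\rm d}\vphi_x).
\end{align}
The Ising model is the case $\rho=\frac12(\delta_1+\delta_{-1})$. The $\vphi^4$
model is the case
\begin{align}
\rho({\rm d}t)\propto\exp\Big(-\frac\mu2t^2-\frac\lambda{4!}t^4\Big){\rm d}t
 \qquad[\lambda>0,~\mu\in\mR].
\end{align}
By the Griffiths inequalities (e.g., \cite{ffs92}),
$\Exp{\vphi_o\vphi_x}_{\beta,\Lambda}$ is nonnegative and nondecreasing in
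$\Lambda$ and $\beta$. We define the two-point function, the susceptibility and
the bubble diagram by
\begin{align}
G_\beta(x)=\lim_{\Lambda\uparrow\Zd}\Exp{\vphi_o\vphi_x}_{\beta,\Lambda},&&
\chi_\beta=\sum_xG_\beta(x),&&
B_\beta=\sum_xG_\beta(x)^2.
\end{align}
The critical point $\bc=\sup\{\beta:\chi_\beta<\infty\}$ lies in $(0,\infty)$.
For the Ising and $\vphi^4$ models, Lebowitz' inequality \cite{l74} implies that
$\chi_\beta\uparrow\infty$ as $\beta\uparrow\bc$. Exchanging two increasing
limits shows that $G_\beta(x)\uparrow G_{\bc}(x)$. For $\beta<\bc$, the Fourier
transform $\hat G_\beta(k)=\sum_xe^{ik\cdot x}G_\beta(x)$ is nonnegative.

We write $e_1,\dots,e_d$ for the unit vectors, $\Lambda_n=[-n,n]^d\cap\Zd$ and
$\veee{x}=|x|\vee1$. The notation $a\asymp b$ means that $a/b$ is bounded away
from zero and infinity.

\subsection{The main results}
\begin{thm}\label{thm:main}
Suppose that one of the following holds:
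\begin{enumerate}[(A)]
\item $J_*\equiv\min_iJ(e_i)>0$, and $\rho$ is arbitrary;
\item the model is the Ising model or the $\vphi^4$ model.
\end{enumerate}
Then there is a $C=C(d,J,\rho)<\infty$ with the following properties.
\begin{enumerate}[(i)]
\item If $d\ge3$, then, for all $\beta\le\bc$ and $L\ge1$,
\begin{align}\label{eq:tube}
\sum_{x\in\Zd:\,|x_1|,|x_2|,|x_3|\le L}G_\beta(x)\le CL^2.
\end{align}
\item If $d>4$, then $B_{\bc}\le C$. If $d=4$, then
$B_\beta\le C\log(2+\chi_\beta)$ for all $\beta<\bc$.
\item If $m\in\{1,2\}$ and $d>2m$, then, for all $\beta<\bc$ and
$r\in(0,\pi]$,
\begin{align}\label{eq:IR}
\int_{[-r,r]^d}\hat G_\beta(k)^m\,{\rm d}^dk\le Cr^{d-2m}.
\end{align}
\end{enumerate}
In case (A), for $0<\beta\le\bc$, the sum in \eqref{eq:tube} is at most
$128L^2/(\beta J_*)$, and
\begin{align}\label{eq:explicit}
B_\beta\le\frac{d}{(\beta J_*)^2}\qquad[d>4].
\end{align}
\end{thm}

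The right-hand side of \eqref{eq:IR} is what the bound
$\hat G_\beta(k)=O(|k|^{-2})$ would give. The next theorem collects the
consequences for the critical behavior. For the Ising model, $M(\beta,h)$
denotes the magnetization in the external field $h>0$. For an integer $L\ge1$
and a bounded, compactly supported $f:\mR^d\to[0,\infty)$, let
\begin{align}
X_L(f)=\frac1{\sqrt{\varSigma_L}}\sum_xf(x/L)\vphi_x,&&
\varSigma_L=\sum_{x,y\in[0,L)^d\cap\Zd}G_\beta(x-y).
\end{align}

\begin{thm}\label{thm:MF}
Let $d>4$, and consider the Ising model, or the $\vphi^4$ model with any
$\lambda>0$ and $\mu\in\mR$. For every coupling satisfying (J1)--(J3), the
following hold.
\begin{enumerate}[(i)]
\item $\chi_\beta\asymp(\bc-\beta)^{-1}$ as $\beta\uparrow\bc$. For the Ising
model, moreover, $M(\beta,0+)\asymp(\beta-\bc)^{1/2}$ as $\beta\downarrow\bc$,
and $M(\bc,h)\asymp h^{1/3}$ as $h\downarrow0$.
\item For each $f$, there is a $C_f<\infty$ such that, for all $\beta\le\bc$,
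$L\ge1$ and $z\in\mR$, the infinite-volume state satisfies
$\Exp{X_L(f)^2}_\beta\le C_f$ and
\begin{align}\label{eq:gauss}
0\le\frac{z^2}2\Exp{X_L(f)^2}_\beta-\log\Exp{e^{zX_L(f)}}_\beta
 \le\frac{C_fz^4}{L^{d-4}}.
\end{align}
In particular, every subsequential scaling limit is Gaussian.
\end{enumerate}
\end{thm}

We call $J$ \emph{monotone} if $J(x)$, $x\ne o$, is a nonincreasing function of
$\|x\|$, where $\|\cdot\|$ is a norm invariant under permutations and sign
changes of the coordinates. Examples are the uniform couplings on balls or boxes
of any radius, and the couplings $e^{-|x|^2}$ and $|x|^{-d-\alpha}$. For
monotone couplings we obtain pointwise estimates.

\begin{thm}\label{thm:pointwise}
Let $J$ be monotone.
\begin{enumerate}[(i)]
\item If $d\ge3$, then, for every $\rho$, there is a $C<\infty$ such that
$G_\beta(x)\le C\veee{x}^{2-d}$ for all $\beta\le\bc$ and $x\in\Zd$.
\item If $d>4$ and $\sum_x|x|^2J(x)<\infty$, then, for the Ising model and for
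the $\vphi^4$ model with any $\lambda>0$ and $\mu\in\mR$,
\begin{align}
G_{\bc}(x)\asymp\veee{x}^{2-d}\qquad[x\in\Zd].
\end{align}
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}[(a)]
\item
The restriction $d>4$ in the bubble condition is optimal, since $B_{\bc}=\infty$
for the nearest-neighbor models when $d=3,4$ \cite{dp25}. The exponent in
\eqref{eq:tube} is attained, by Theorem~\ref{thm:pointwise}(ii). In dimension
$3$, \eqref{eq:tube} says that the anomalous dimension $\eta$ is nonnegative if
it exists.
\item
In \cite{s15}, $\beta=1$ and the parameter $\mu$ is varied. The constants in
case (A) do not depend on $\rho$. Those bounds therefore hold for all
$\lambda>0$ and all $\mu$ down to the critical value $\mu_{\rm c}(\lambda)$.
\item
We do not prove $\hat G_\beta(k)=O(|k|^{-2})$ for each individual $k$, nor a
pointwise bound on $G_{\bc}(x)$ for non-monotone $J$. We also do not show that
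$|x|^{d-2}G_{\bc}(x)$ converges, which is proved in \cite{s15} for small
$\lambda$. The method needs the mirror symmetry (J2) and one-component spins.
\item
The new ingredients are in Sections~\ref{s:cone}, \ref{ss:L1} and \ref{ss:L2}.
The Gaussian variables in Section~\ref{ss:grad} are those of the
Hubbard--Stratonovich transformation; a Gaussian decoupling is combined with the
FKG lattice condition also in \cite{b26}, for an interface estimate in the
inverse-square Ising chain. The doubling inequality \eqref{eq:double} is
analogous to the sliding-scale infrared bound of \cite{ad21}, which rests on
reflection positivity. Given the upper bounds, Theorem~\ref{thm:MF} follows
classical lines, and Theorem~\ref{thm:pointwise}(ii) is an adaptation of the
nearest-neighbor argument of Duminil-Copin and Panis \cite{dp25}.
\end{enumerate}
\end{rmk}

\subsection{Organization}
In Section~\ref{s:cone}, we prove reflection positivity for increasing linear
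functions and deduce a bound on gradients of the field. In
Section~\ref{s:proof}, we use these to prove Theorems~\ref{thm:main} and
\ref{thm:MF}. Section~\ref{s:pointwise} deals with monotone couplings and proves
Theorem~\ref{thm:pointwise}.

\section{Reflection of increasing functions}\label{s:cone}
In this section and in Sections~\ref{ss:L1}--\ref{ss:L2}, we fix
$\beta\in(0,\bc)$ and write $G=G_\beta$. For finitely supported functions $f,g$
on $\Zd$, let
\begin{align}
\vphi(f)=\sum_xf(x)\vphi_x,&&
(f,g)_G=\sum_{x,y}f(x)\,G(x-y)\,g(y),&&
\|f\|_G^2=(f,f)_G.
\end{align}
The form $(\cdot,\cdot)_G$ is positive semidefinite, being a limit of
covariances. It is invariant under translations and coordinate reflections. We
write $(\tau_i^\ell f)(x)=f(x-\ell e_i)$, and $(\theta f)(x)=f(\theta x)$ for a
reflection $\theta$. The usual $\ell^p$ norm is denoted by $\|\cdot\|_p$.

\subsection{Positivity on a cone}
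By a \emph{ferromagnet} on a finite set, we mean a probability measure
proportional to
$\exp(\sum_{\{x,y\}}\tJ_{x,y}\vphi_x\vphi_y)\prod_x\nu_x({\rm d}\vphi_x)$ with
$\tJ_{x,y}\ge0$. The measures $\nu_x$ are arbitrary; they may contain external
fields of either sign, and they may be point masses. The FKG inequality
\cite{ffs92,fkg71} says that, under any ferromagnet, two square-integrable
nondecreasing functions have nonnegative covariance.

\begin{lmm}\label{lmm:cone}
Let $\theta$ be a reflection and let $\Lambda=\theta\Lambda$ be finite. Let
$\cG$ be a $\sigma$-field, possibly on an enlarged probability space, such that
the conditional law of $(\vphi_x)_{x\in\Lambda}$ given $\cG$ is almost surely a
$\theta$-invariant ferromagnet. Then, for every $f\ge0$ on $\Lambda$ and every
square-integrable $\cG$-measurable $Y$,
\begin{align}
\mE\Big[\big(\vphi(f)+Y\big)\big(\vphi(\theta f)+Y\big)\Big]\ge0.
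\end{align}
\end{lmm}

\begin{proof}
By the $\theta$-invariance, the two factors have the same conditional mean.
The left-hand side therefore equals
\begin{align}
\mE\Big[\Cov\big(\vphi(f),\vphi(\theta f)\,\big|\,\cG\big)\Big]
 +\mE\Big[\mE\big[\vphi(f)+Y\,\big|\,\cG\big]^2\Big].
\end{align}
The first term is nonnegative by the FKG inequality.
\end{proof}

Note that $f$ does not have to be supported on one side of the mirror.

\begin{prp}\label{prp:CS}
Let $\theta$ be the reflection in the plane $A=\{x:x_i=s\}$, where $s\in\mZ$.
If $f$ and $h$ are finitely supported and nonnegative outside $A$, then
\begin{align}
(f,\theta f)_G&\ge0,\label{eq:pos}\\
(f,\theta h)_G&\ge-\sqrt{(f,\theta f)_G}\;\|h\|_G.\label{eq:CS}
\end{align}
\end{prp}

\begin{proof}
Let $\Lambda=\theta\Lambda$ be finite, and let $\cG$ be generated by the spins
in $A\cap\Lambda$. Since $\theta$ fixes each point of $A$, (J2) shows that the
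conditional law is a $\theta$-invariant ferromagnet. We apply
Lemma~\ref{lmm:cone} to the restriction of $f$ to the complement of $A$, with
$Y=\sum_{x\in A}f(x)\vphi_x$. Letting $\Lambda\uparrow\Zd$, we obtain
\eqref{eq:pos}.

For $u\ge0$, the function $f+uh$ is again nonnegative outside $A$. Hence
\begin{align}
0\le(f,\theta f)_G+2u\,(f,\theta h)_G+u^2(h,\theta h)_G
 \le(f,\theta f)_G+2u\,(f,\theta h)_G+u^2\|h\|_G^2.
\end{align}
Optimizing over $u\ge0$ gives \eqref{eq:CS}.
\end{proof}

\subsection{Bound on gradients}\label{ss:grad}
\begin{prp}\label{prp:grad}
Under the hypothesis of Theorem~\ref{thm:main}, there are an integer
$\ell_0\ge1$ and a $K<\infty$ with the following property. Let
$\cL=\{2^j\ell_0:j\ge0\}$. For every $i$, every $\ell\in\cL$ and every finitely
supported $g\ge0$ whose support lies in a plane $\{x_i=s\}$,
\begin{align}\label{eq:grad}
\|g-\tau_i^\ell g\|_G^2\le K\ell\,\|g\|_2^2.
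\end{align}
In case (A), we can take $\ell_0=1$ and $K=1/(\beta J_*)$. In both cases,
$\ell_0$ and $K$ can be chosen independently of $\beta\in[\bc/2,\bc)$.
\end{prp}

\begin{proof}
We take $i=1$ and omit the index of $\tau$. Let $\theta$ be the reflection in
the plane supporting $g$. The function $h=\tau^\ell g-g$ is nonnegative outside
that plane, and $h-\theta h=\tau^\ell g-\tau^{-\ell}g$. By \eqref{eq:pos},
\begin{align}\label{eq:double}
\|g-\tau^{2\ell}g\|_G^2=2\|h\|_G^2-2(h,\theta h)_G\le2\|g-\tau^\ell g\|_G^2.
\end{align}
It therefore suffices to prove \eqref{eq:grad} for $\ell=\ell_0$.

\medskip\noindent\textit{Case (A).}
Let $\kappa=\beta J(e_1)$. We may assume that $g$ is supported on $\{x_1=1\}$.
Let $\theta$ now be the reflection in $\{x_1=\frac12\}$, and let
$\Lambda=\theta\Lambda$ be finite and contain the support of $g$. For each
$a\in\Lambda$ with $a_1=1$, define
\begin{align}
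\psi_a=\frac{\vphi_a+\vphi_{\theta a}}2+\zeta_a,
\end{align}
where the $\zeta_a$ are independent centered Gaussian variables with variance
$1/(4\kappa)$, independent of $\vphi$. Let $\cG$ be generated by the $\psi_a$.
Conditioning on $\cG$ multiplies the law of $\vphi$ by a constant times
\begin{align}
\prod_a\exp\Big(2\kappa\psi_a(\vphi_a+\vphi_{\theta a})-\frac\kappa2
 (\vphi_a^2+\vphi_{\theta a}^2)-\kappa\vphi_a\vphi_{\theta a}\Big).
\end{align}
The last term in the exponent exactly cancels the coupling between $a$ and
$\theta a$. The conditional law is thus a $\theta$-invariant ferromagnet.

We apply Lemma~\ref{lmm:cone} with $f=g$ and $Y=-\sum_ag(a)\psi_a$. With
$U=\frac12\vphi(g-\theta g)$ and $Z=\sum_ag(a)\zeta_a$, the two factors in the
lemma are $U-Z$ and $-U-Z$. Hence
$\mE[U^2]\le\mE[Z^2]=\|g\|_2^2/(4\kappa)$. Letting $\Lambda\uparrow\Zd$, we obtain
$\|g-\theta g\|_G^2\le\|g\|_2^2/\kappa$, which is \eqref{eq:grad} for $\ell=1$.

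\medskip\noindent\textit{Case (B).}
By (J2)--(J3), there is a $p$ with $J(p)>0$ and $p_1>0$. We may assume that $g$
is supported on $A=\{x_1=0\}$. Let $\theta$ be the reflection in $A$, let
$\Lambda=\theta\Lambda$ be large, and let $\cG$ be generated by the spins in
$A\cap\Lambda$. Set
\begin{align}
X=\sum_zg(z)\vphi_{z+p},&&
X'=\sum_zg(z)\vphi_{z+\theta p},&&
h_z=\beta\sum_{y\in\Lambda}J(y-z)\vphi_y.
\end{align}
Since $X$ and $X'$ have the same conditional law given $\cG$,
\begin{align}\label{eq:XX}
\Exp{(X-X')^2}_{\beta,\Lambda}\le4\,\mE\big[\Var(X\,|\,\cG)\big].
\end{align}
Below we find random variables $W$, $\xi$ and constants $c,C\in(0,\infty)$,
uniform in $\Lambda$ and $\beta\in[\bc/2,\bc)$, such that
\begin{align}\label{eq:three}
W-cX\text{ is nondecreasing},&&
W+\xi\text{ is $\cG$-measurable},&&
\Exp{\xi^2}_{\beta,\Lambda}\le C\|g\|_2^2.
\end{align}
By the first property and the FKG inequality,
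$c^2\Var(X\,|\,\cG)\le\Var(W\,|\,\cG)$. By the second,
$\Var(W\,|\,\cG)=\Var(\xi\,|\,\cG)$. Then \eqref{eq:XX} and the third property
yield $\|g-\tau^{2p_1}g\|_G^2\le4Cc^{-2}\|g\|_2^2$. By the triangle inequality,
a bound of this form holds for every fixed multiple of $2p_1$. We take for
$\ell_0$ a common multiple of the numbers so obtained in the $d$ directions.

It remains to verify \eqref{eq:three}. For the Ising model, let
\begin{align}
W=\sum_zg(z)\tanh h_z,&&
\xi=\sum_zg(z)\xi_z,&&
\xi_z=\vphi_z-\tanh h_z.
\end{align}
The first property holds with $c=\frac12\bc J(p)/\cosh^2(\bc\hat J)$, and the
second is clear. We have $\Exp{\xi_z^2}\le1$, and $\xi_z$ is orthogonal to every
function that does not depend on $\vphi_z$. For $z'\ne z$, replacing $\vphi_z$
by $0$ changes $\xi_{z'}$ by at most $\beta J(z-z')$. Hence
$|\Exp{\xi_z\xi_{z'}}|\le\beta J(z-z')$, so that
$\Exp{\xi^2}\le(1+\beta\hat J)\|g\|_2^2$.

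For the $\vphi^4$ model, let $\sH$ be the full Hamiltonian in $\Lambda$,
including the single-site terms, and let
\begin{align}
W=\sum_zg(z)h_z,&&
\xi=\sum_zg(z)\xi_z,&&
\xi_z=\frac{\partial\sH}{\partial\vphi_z}=\mu\vphi_z+\frac\lambda6\vphi_z^3-h_z.
\end{align}
The first two properties hold with $c=\frac12\bc J(p)$. Let
$m=\max_z\Exp{\vphi_z^2}_{\beta,\Lambda}$. Integration by parts and $g\ge0$ give
\begin{align}
\Exp{\xi^2}=\sum_{z,z'}g(z)g(z')\Big\langle\frac{\partial^2\sH}
 {\partial\vphi_z\partial\vphi_{z'}}\Big\rangle
 \le\Big(|\mu|+\frac\lambda2m\Big)\|g\|_2^2.
\end{align}
At a vertex $z$ attaining the maximum, integration by parts also gives
$1=\Exp{\vphi_z\xi_z}\ge(\mu-\beta\hat J)m+\frac\lambda6m^2$. Thus $m$ is
bounded uniformly in $\Lambda$ and $\beta\le\bc$. This proves \eqref{eq:three}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}
We first bound sums of $G$ over tubes (Section~\ref{ss:L1}), using only
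Proposition~\ref{prp:grad}. We then feed this bound into \eqref{eq:CS} and sum
over all positions of the mirror, which controls $G$ in $\ell^2$
(Section~\ref{ss:L2}). Theorems~\ref{thm:main} and \ref{thm:MF} are concluded
in Sections~\ref{ss:concl} and \ref{ss:MF}.

\subsection{Bound on sums of the two-point function}\label{ss:L1}
\begin{prp}\label{prp:L1}
Let $d\ge3$. For every set $I$ of three coordinates and every $\ell\in\cL$,
\begin{align}\label{eq:L1}
\sum_{x\in\Zd}G(x)\prod_{i\in I}\Big(1-\frac{|x_i|}\ell\Big)_+\le K\ell^2.
\end{align}
\end{prp}

\begin{proof}
Let $\ell_1,\dots,\ell_d\in\cL$ and $V=\prod_i\ell_i$, and let $f$ be the
uniform probability distribution on $\prod_i\{0,\dots,\ell_i-1\}$. Then
\begin{align}\label{eq:fejer}
\|f\|_G^2=\frac1V\sum_xG(x)\prod_{i=1}^d\Big(1-\frac{|x_i|}{\ell_i}\Big)_+
 \le\frac{\chi_\beta}V.
\end{align}
Doubling $\ell_i$ replaces $f$ by $f'=\frac12(f+\tau_i^{\ell_i}f)$. The function
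$f$ is the sum of its $\ell_i$ restrictions to the planes $\{x_i=s\}$, and each
restriction has squared $\ell^2$ norm $1/(\ell_iV)$. By the parallelogram law,
the triangle inequality and Proposition~\ref{prp:grad},
\begin{align}\label{eq:step}
\|f\|_G^2-\|f'\|_G^2=\frac14\|f-\tau_i^{\ell_i}f\|_G^2
 \le\frac14\,\ell_i^2\,\frac{K\ell_i}{\ell_iV}=\frac{K\ell_i^2}{4V}.
\end{align}

We start from $\ell_i=\ell$ for $i\in I$ and $\ell_i=\ell'$ for $i\notin I$, and
double the three sides in $I$ one after another. By \eqref{eq:step}, this
decreases $\|f\|_G^2$ by at most
$\frac14(1+\frac12+\frac14)K\ell^2/V\le\frac12K\ell^2/V$. After these three
steps, the ratio $\ell^2/V$ has been halved. We repeat the procedure
indefinitely. By \eqref{eq:fejer}, the squared norm tends to zero. Hence the
initial $f$ satisfies $\|f\|_G^2\le K\ell^2/V$. Multiplying by $V$ and letting
$\ell'\to\infty$, we obtain \eqref{eq:L1}.
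\end{proof}

\subsection{Bound on the bubble diagram}\label{ss:L2}
From now on, $f_\ell$ is the uniform probability distribution on
$\{0,\dots,\ell-1\}^d$.

\begin{prp}\label{prp:L2}
Let $d\ge4$ and $\ell\in\cL$. Then
\begin{align}\label{eq:L2}
\|G*f_\ell\|_2^2-\|G*f_{2\ell}\|_2^2\le\frac d2K^2\ell^{4-d}.
\end{align}
\end{prp}

\begin{proof}
Let $F=G*f_\ell$. We first show that, for every $i$,
\begin{align}\label{eq:gradF}
\|F-\tau_i^\ell F\|_2^2\le2K^2\ell^{4-d}.
\end{align}
We take $i=1$ and write $x=(x_1,x_\perp)$. For $s\in\mZ$, let $\theta_s$ be the
reflection in $A_s=\{x_1=s\}$, and let $T_s=(f_\ell,\theta_sf_\ell)_G$.

Let $g\ge0$ be finitely supported in $A_s$, and let $t=\pm\ell$. The function
$h=\tau_1^{-t}g-g$ is nonnegative outside $A_s$, and $\theta_sh=\tau_1^tg-g$. By
\eqref{eq:CS} and Proposition~\ref{prp:grad},
\begin{align}
\sum_{x\in A_s}g(x)\big(F(x)-F(x+te_1)\big)=-(f_\ell,\theta_sh)_G
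 \le\sqrt{K\ell\,T_s}\;\|g\|_2.
\end{align}
We choose $g(x)=(F(x)-F(x+te_1))_+$ on a finite subset of $A_s$, and let that
subset increase to $A_s$. This gives
\begin{align}\label{eq:onesided}
\sum_{x\in A_s}\big(F(x)-F(x+te_1)\big)_+^2\le K\ell\,T_s.
\end{align}
This bound is one-sided. However, it holds for both signs of $t$ and for all
$s$, and every difference $F(x)-F(x+\ell e_1)$ appears once with each sign.
Summing \eqref{eq:onesided} over $s$ and $t$, we obtain
\begin{align}\label{eq:sumT}
\|F-\tau_1^\ell F\|_2^2\le2K\ell\sum_{s\in\mZ}T_s.
\end{align}

The sum on the right-hand side is a sum of $G$ over a tube in the direction
$e_1$. Indeed, since $G\ge0$,
\begin{align}
\sum_sT_s&=\sum_{x,y}f_\ell(x)f_\ell(y)\sum_sG(x_1+y_1-2s,\,x_\perp-y_\perp)
 \nonumber\\
&\le\sum_{x,y}f_\ell(x)f_\ell(y)\sum_{u\in\mZ}G(u,\,x_\perp-y_\perp)
 =\ell^{1-d}\sum_xG(x)\prod_{j=2}^d\Big(1-\frac{|x_j|}\ell\Big)_+.
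\end{align}
Since $d\ge4$, we can use Proposition~\ref{prp:L1} with $I=\{2,3,4\}$. We obtain
$\sum_sT_s\le K\ell^{3-d}$, and \eqref{eq:sumT} gives \eqref{eq:gradF}.

Now let $F_0=F$ and $F_i=\frac12(1+\tau_i^\ell)F_{i-1}$, so that
$F_d=G*f_{2\ell}$. The operators $\frac12(1+\tau_j^\ell)$ are contractions of
$\ell^2(\Zd)$ and commute with translations. Therefore
\begin{align}
\|F_{i-1}\|_2^2-\|F_i\|_2^2=\frac14\|(1-\tau_i^\ell)F_{i-1}\|_2^2
 \le\frac14\|(1-\tau_i^\ell)F\|_2^2\le\frac12K^2\ell^{4-d}.
\end{align}
Summing over $i$ completes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}\label{ss:concl}
\begin{proof}[Proof of (i)]
Given $L\ge1$, let $\ell$ be the smallest element of $\cL$ with $\ell\ge2L$. On
the set in \eqref{eq:tube}, the product in \eqref{eq:L1} with $I=\{1,2,3\}$ is
at least $\frac18$. The sum in \eqref{eq:tube} is thus at most $8K\ell^2$. Here
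$\ell\le4L\vee\ell_0$, and $\ell\le4L$ in case (A). This proves the claim for
$\beta\in[\bc/2,\bc)$, and the explicit bound in case (A) for all
$\beta\in(0,\bc)$. The claim extends to smaller $\beta$ by monotonicity, and
both bounds extend to $\bc$ by monotone convergence.
\end{proof}

\begin{proof}[Proof of (ii)]
By Young's inequality, $\|G*f_\ell\|_2^2\le\chi_\beta^2\ell^{-d}$, which tends
to zero as $\ell\to\infty$. For $d>4$, summing \eqref{eq:L2} over the scales
$\ell,2\ell,4\ell,\dots$ gives
\begin{align}\label{eq:L2sum}
\|G*f_\ell\|_2^2\le dK^2\ell^{4-d}\qquad[\ell\in\cL].
\end{align}
Since $0\le G\le\ell_0^d\,G*f_{\ell_0}$, we obtain
$B_\beta\le dK^2\ell_0^{d+4}$. In case (A) this is \eqref{eq:explicit}. Both
bounds extend to $\bc$ by monotone convergence. For $d=4$, summing over the
first $j$ scales gives
$\|G*f_{\ell_0}\|_2^2\le2K^2j+\chi_\beta^2\,2^{-4j}$, and we choose
$j=\lceil\log_2(2+\chi_\beta)\rceil$.
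\end{proof}

\begin{proof}[Proof of (iii)]
By \eqref{eq:L1}--\eqref{eq:fejer} and \eqref{eq:L2sum}, we have
\begin{align}
\int_{[-\pi,\pi]^d}\hat G_\beta(k)^m|\hat f_\ell(k)|^2\,{\rm d}^dk
 \le C\ell^{d-2m-2(d-2m)}=C\ell^{2m-d}\qquad[\ell\in\cL].
\end{align}
This holds for all $\beta<\bc$, because the left-hand side is $(2\pi)^d$ times
$\|f_\ell\|_G^2$ or $\|G*f_\ell\|_2^2$, and these are nondecreasing in $\beta$.
Moreover, $|\hat f_\ell(k)|\ge(2/\pi)^d$ on $[-\pi/\ell,\pi/\ell]^d$. For
$r\le\pi/\ell_0$, we take the largest $\ell\in\cL$ with $\ell\le\pi/r$. For
$r>\pi/\ell_0$, we use the bounds on $G_\beta(o)$ and $B_\beta$ from (i) and
(ii).
\end{proof}

\subsection{Mean-field behavior}\label{ss:MF}
\begin{proof}[Proof of Theorem~\ref{thm:MF}(i)]
We use the following known results, valid for summable translation-invariant
ferromagnetic couplings. If $B_{\bc}<\infty$, then
$\chi_\beta\asymp(\bc-\beta)^{-1}$ for the Ising and $\vphi^4$ models
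\cite{a82,ag83}. Under the same condition, the Ising model satisfies
$M(\beta,0+)\asymp(\beta-\bc)^{1/2}$ and $M(\bc,h)\asymp h^{1/3}$
\cite{abf87,af86}. (See also \cite{ffs92}. In these works, reflection positivity
serves only to bound the bubble diagram; they are applied without it in
\cite{hhs08,s07}.) The hypothesis $B_{\bc}<\infty$ is
Theorem~\ref{thm:main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MF}(ii)]
Let $h\ge0$ be finitely supported, and let $\kappa_2$ and $\kappa_4$ be the
second and fourth cumulants of $\vphi(h)$ in a finite volume. We use two
classical bounds. First, by the Lee--Yang property \cite{n75,sg73},
\begin{align}\label{eq:LY}
0\le\frac{z^2}2\kappa_2-\log\Exp{e^{z\vphi(h)}}\le\frac{z^4}{4!}|\kappa_4|
 \qquad[z\in\mR].
\end{align}
Second, the tree-diagram bound gives
\begin{align}\label{eq:tree}
|\kappa_4|\le c_\rho\sum_u(G_\beta*h)(u)^4,
\end{align}
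where $c_\rho=2$ for the Ising model \cite{a82} and $c_\rho=\lambda$ for the
$\vphi^4$ model \cite{bfs83}. The moments of $\vphi(h)$ increase with the
volume, so \eqref{eq:LY} holds in infinite volume with $|\kappa_4|$ replaced by
the right-hand side of \eqref{eq:tree}.

Let $q=L^df_L$ be the indicator function of $[0,L)^d\cap\Zd$. The function
$f(\cdot/L)$ is bounded by $\|f\|_\infty$ times a sum of translates of $q$, whose
number does not depend on $L$. This gives the bound on $\Exp{X_L(f)^2}_\beta$.
It also reduces \eqref{eq:gauss} to
\begin{align}\label{eq:L4}
\|G_\beta*q\|_4^4\le CL^{4-d}\varSigma_L^2.
\end{align}
Choose $\ell\in\cL$ with $L\le\ell\le2\ell_0L$. Then $q\le\ell^df_\ell$, and
\eqref{eq:L2sum} gives $\|G_\beta*q\|_2^2\le CL^{d+4}$, uniformly in
$\beta\le\bc$. Next, for every $y\in\Zd$, the Schwarz inequality gives
\begin{align}
\varSigma_L\ge\big(q,q(\cdot-y)\big)_G=\sum_xG_\beta(x+y)\prod_i(L-|x_i|)_+
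 \ge\Big(\frac L2\Big)^d\sum_{x:\,\|x\|_\infty\le L/2}G_\beta(x+y).
\end{align}
Hence $\|G_\beta*q\|_\infty\le2^dL^{-d}\varSigma_L$. The two estimates together
imply \eqref{eq:L4}.

Finally, a nonnegative linear combination of the variables $X_L(f)$ is again of
this form. Thus, for any subsequential limit of finitely many of them, the joint
moment generating function is Gaussian on the positive orthant. By analyticity,
the joint law is Gaussian.
\end{proof}

\section{Pointwise bounds for monotone couplings}\label{s:pointwise}
In this section, $J$ is monotone. Then $J(e_1)=\max_xJ(x)>0$, so we are in case
(A). We write $g_\beta(n)=G_\beta(ne_1)$.

\subsection{The upper bound}
Let $\theta$ be the reflection in a plane $\{x_i=c\}$ with $2c\in\mZ$, or in a
plane $\{x_i\pm x_j=c\}$ with $c\in\mZ$. If $x\ne y$ lie strictly on the same
side of the plane, then
\begin{align}\label{eq:monoJ}
J(x-y)\ge J(x-\theta y).
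\end{align}
This is because the norm is convex and even along each line perpendicular to
the plane through the origin that is parallel to the mirror. The
Messager--Miracle-Sol\'e inequality \cite{h77,mms77} needs only
\eqref{eq:monoJ}, and not reflection positivity. We recall the argument.

\begin{lmm}\label{lmm:MMS}
If $x$ and $y$ lie strictly on the same side of the plane, then
$G_\beta(x-y)\ge G_\beta(x-\theta y)$.
\end{lmm}

\begin{proof}
We work in a finite $\theta$-invariant volume. For $u$ on the given side, let
$t_u=(\vphi_u+\vphi_{\theta u})/\sqrt2$ and
$q_u=(\vphi_u-\vphi_{\theta u})/\sqrt2$. The a priori measure is invariant under
$q_u\mapsto-q_u$. Condition on all $t_u$, all $|q_u|$ and the spins in the
plane. The signs of the $q_u$ then form an Ising model without external field,
with couplings $\beta(J(u-v)-J(u-\theta v))|q_uq_v|\ge0$. Hence
$\Exp{\vphi_x\vphi_y}-\Exp{\vphi_x\vphi_{\theta y}}=\Exp{q_xq_y}\ge0$.
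\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}(i)]
By Lemma~\ref{lmm:MMS}, $G_\beta(x)$ is nonincreasing in each $|x_i|$, and
$G_\beta(x+e_i-e_j)\le G_\beta(x)$ whenever $i\ne j$ and $x_i\ge x_j\ge1$.
Therefore
\begin{align}\label{eq:sandwich}
g_\beta(\|x\|_1)\le G_\beta(x)\le g_\beta(\|x\|_\infty).
\end{align}
By \eqref{eq:tube}, we have
$(2n+1)^dg_\beta(dn)\le\sum_{x\in\Lambda_n}G_\beta(x)\le Cn^2$ for $n\ge1$, and
$G_\beta(o)\le C$. Since $g_\beta$ is nonincreasing, the claim follows from
\eqref{eq:sandwich}.
\end{proof}

\subsection{Two lemmas on Ising models}
In this subsection, we consider Ising spins $\sigma$ on a finite set, with
general couplings $\tJ\ge0$, and write $\Exp{\cdot}_{\tJ}$ for the expectation.
The first lemma is a form of the Simon--Lieb inequality \cite{l80,s80}; see also
\cite{dmps26}.

\begin{lmm}\label{lmm:SL}
If $0\le\tJ'\le\tJ$, then
\begin{align}
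\Exp{\sigma_x\sigma_z}_{\tJ}\le\Exp{\sigma_x\sigma_z}_{\tJ'}+\sum_{u,v}
 \Exp{\sigma_x\sigma_u}_{\tJ'}\,(\tJ-\tJ')_{u,v}\,\Exp{\sigma_v\sigma_z}_{\tJ}.
\end{align}
\end{lmm}

\begin{proof}
We may assume $x\ne z$. Split each bond into an \emph{old} bond with coupling
$\tJ'$ and a parallel \emph{new} bond with coupling $\tJ-\tJ'$. We use the
random-current representation and the switching lemma for a graph and a subgraph
\cite{a82,ads15}. Let $\mathbf n$ be a current on all bonds, and let
$\mathbf n'$ be a sourceless current on the old bonds. Then
$\Exp{\sigma_x\sigma_z}_{\tJ}-\Exp{\sigma_x\sigma_z}_{\tJ'}$ is the normalized
weight of the pairs such that $\mathbf n$ has sources $\{x,z\}$, and $x$ is not
connected to $z$ by old bonds of $\mathbf n+\mathbf n'$.

For such a pair, parity forces $\mathbf n\ge1$ on some new bond $\{u,v\}$ such
that $u$ is connected to $x$ by old bonds. We remove one unit of current from
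that bond, at the cost of a factor at most $(\tJ-\tJ')_{u,v}$. The sources of
$\mathbf n$ become $\{x,z\}\triangle\{u,v\}$. Switching along the connection
from $x$ to $u$ bounds the remaining sum by
$\Exp{\sigma_x\sigma_u}_{\tJ'}\Exp{\sigma_v\sigma_z}_{\tJ}$.
\end{proof}

The second lemma extends the folded currents of \cite{adtw19,dp25} to couplings
that jump over the mirror. Let the vertex set be a disjoint union
$H\cup\theta H$, where $\theta$ is an involution preserving $\tJ$. Suppose that
$\tJ_{u,v}\ge\tJ_{u,\theta v}$ for distinct $u,v\in H$. For $S\subset H$ and
$x,u\in H$, define
\begin{gather}
\tJ^S_{u,v}=(\tJ_{u,v}-\tJ_{u,\theta v})\ind{u,v\in S}\quad[u\ne v],\qquad
G^S(x,u)=\ind{x,u\in S}\Exp{\sigma_x\sigma_u}_{\tJ^S},\\
D(x,u)=\Exp{\sigma_x\sigma_u}_{\tJ}-\Exp{\sigma_x\sigma_{\theta u}}_{\tJ}.
\end{gather}

\begin{lmm}\label{lmm:fold}
There is a random set $S\subset H$ such that, for all $x,u,v\in H$,
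\begin{gather}
\mP(v\notin S)=\Exp{\sigma_v\sigma_{\theta v}}_{\tJ},\qquad
\mE\big[G^S(x,u)\big]=D(x,u),\label{eq:fold1}\\
\mE\big[G^S(x,u)\ind{v\notin S}\big]\le D(x,u)\,
 \Exp{\sigma_v\sigma_{\theta v}}_{\tJ}.\label{eq:fold2}
\end{gather}
\end{lmm}

\begin{proof}
Write $\sigma'_u=\sigma_{\theta u}$ for $u\in H$. Up to an additive constant,
minus the Hamiltonian equals
\begin{align}
\sum_{\{u,v\}\subset H}(\tJ_{u,v}-\tJ_{u,\theta v})(\sigma_u\sigma_v
 +\sigma'_u\sigma'_v)+\frac12\sum_{u,v\in H}\tJ_{u,\theta v}(\sigma_u+\sigma'_u)
 (\sigma_v+\sigma'_v).
\end{align}
We expand the exponential of each term in a power series. The resulting terms
are indexed by multigraphs on $H$, with \emph{inner} edges from the first sum
and \emph{crossing} edges (possibly loops) from the second. After summation over
$\sigma$ and $\sigma'$, each multigraph has a nonnegative weight. We normalize
these weights to a probability measure. Let $S$ be the set of vertices that are
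not connected by inner edges to an endpoint of a crossing edge.

The factor of an inner edge $\{u,v\}$ vanishes unless
$\sigma_u\sigma'_u=\sigma_v\sigma'_v$. The factor of a crossing edge vanishes
unless $\sigma=\sigma'$ at its endpoints. Thus only configurations with
$\sigma=\sigma'$ on $H\setminus S$ contribute. Moreover, no edge joins $S$ to
$H\setminus S$. If we fix $S$ and the edges in $H\setminus S$, then the edges in
$S$ are arbitrary inner edges. Their sum reconstructs two independent Ising
models $\sigma,\sigma'$ on $S$ with couplings $\tJ^S$. Inserting the observables
$\sigma_v\sigma'_v$ and $\sigma_x(\sigma_u-\sigma'_u)$, we obtain
\eqref{eq:fold1}.

In the same way, the left-hand side of \eqref{eq:fold2} is the normalized sum
over multigraphs with $v\notin S$, with $\sigma_x(\sigma_u-\sigma'_u)$ inserted.
Fix the inner-edge component $\mathcal C$ of $u$, together with its edges. The
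contribution vanishes unless $\mathcal C$ contains $x$, does not contain $v$,
and meets no crossing edge. In that case it is a product of two factors. The
factor from $\mathcal C$ is nonnegative, since only $\sigma'=-\sigma$ on
$\mathcal C$ contributes. The other factor is the expansion of the model with
$\mathcal C\cup\theta\mathcal C$ deleted, restricted to $v\notin S$. By
\eqref{eq:fold1} for that model and the Griffiths inequality, the restriction
costs a factor at most $\Exp{\sigma_v\sigma_{\theta v}}_{\tJ}$. Summing over
$\mathcal C$ without the restriction gives at most $D(x,u)$.
\end{proof}

\subsection{The lower bound}
We now assume the hypothesis of Theorem~\ref{thm:pointwise}(ii). For $t>0$, let
\begin{align}
w(t)=t^{2-d}+\sum_{y:\,y_1\ge t/2}J(y).
\end{align}
This function is nonincreasing. Since $d>4$ and $J$ has finite variance,
\begin{align}\label{eq:w}
\sum_{t=1}^\infty t\,w(t)<\infty,&&\lim_{t\to\infty}t^2w(t)=0.
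\end{align}

\begin{prp}\label{prp:flux}
There is a $c>0$ such that, for all sufficiently large $n$,
\begin{align}\label{eq:flux}
\sum_{t=1}^{2n+1}w(t)\sum_{y\in\mZ^{d-1}:\,\|y\|_\infty\le n}
 \Big(G_{\bc}(n+1-t,y)-G_{\bc}(n+t,y)\Big)\ge c.
\end{align}
\end{prp}

\begin{proof}
Fix $\beta<\bc$ and $M>n$. Let $\theta$ range over the $2d$ reflections in the
planes $\{x_i=\pm(n+\frac12)\}$, and let $H_\theta$ be the corresponding
half-space of $\Zd$ containing $o$. Then $\bigcap_\theta H_\theta=\Lambda_n$.

We first consider the Ising model, with $\tJ_{u,v}=\beta J(u-v)$. By
\eqref{eq:monoJ}, Lemma~\ref{lmm:fold} applies to each $\theta$ in the volume
$\Lambda_M\cup\theta\Lambda_M$. Let $S_\theta$ be the resulting random sets,
sampled independently, and let $D_\theta$ be the corresponding function $D$.
Define $\tJ'=\min_\theta\tJ^{S_\theta}$, and let $E$ be the event that
$o\in S_\theta$ for all $\theta$.

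On $E$, the correlation $\Exp{\sigma_o\sigma_u}_{\tJ'}$ vanishes unless
$u\in\bigcap_\theta S_\theta\subset\Lambda_n$. By the Griffiths inequality, it is
at most $G^{S_\theta}(o,u)$ for every $\theta$. Moreover,
$\tJ-\tJ'\le\sum_\theta(\tJ-\tJ^{S_\theta})$. For $u\in S_\theta$, the difference
$(\tJ-\tJ^{S_\theta})_{u,v}$ is at most $\tJ_{u,\theta v}$ if $v\in S_\theta$,
and it equals $\tJ_{u,v}$ otherwise. We apply Lemma~\ref{lmm:SL} in $\Lambda_M$,
multiply by the indicator of $E$ and take the expectation. By
\eqref{eq:fold1}--\eqref{eq:fold2},
\begin{align}\label{eq:avgSL}
\mP(E)\Exp{\sigma_o\sigma_z}\le\ind{z\in\Lambda_n}\Exp{\sigma_o\sigma_z}
 +\sum_\theta\sum_{u\in\Lambda_n}D_\theta(o,u)\sum_{v\in\Lambda_M}R_\theta(u,v)
 \Exp{\sigma_v\sigma_z},
\end{align}
where $\mP(E)\ge1-\sum_\theta\Exp{\sigma_o\sigma_{\theta o}}$ and
\begin{align}\label{eq:R}
R_\theta(u,v)=\begin{cases}
 \tJ_{u,v}&[v\notin H_\theta],\\
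 \tJ_{u,\theta v}+\tJ_{u,v}\Exp{\sigma_v\sigma_{\theta v}}&[v\in H_\theta].
 \end{cases}
\end{align}
Here $D_\theta$ and the correlations between mirror images are computed in
$\Lambda_M\cup\theta\Lambda_M$, and the other correlations in $\Lambda_M$.

For the $\vphi^4$ model, we use the Griffiths--Simon construction \cite{sg73} in
the normalization of \cite[Section~2.1]{s15}. Each vertex $x$ is replaced by $N$
Ising spins $\sigma_{(x,i)}$, with couplings
\begin{align}
\tJ_{(x,i),(y,j)}=\epsilon^2\beta J(x-y)+I\delta_{x,y},&&
\epsilon^4=\frac2{\lambda N^3},&&
I=\frac1N-\mu\epsilon^2
\end{align}
between distinct spins. In a fixed finite volume, the two-point function of the
block variables $\epsilon\sum_i\sigma_{(x,i)}$ converges to
$\Exp{\vphi_x\vphi_y}$ as $N\to\infty$. Since $I/\epsilon^2\to\infty$, the
hypothesis of Lemma~\ref{lmm:fold} holds for large $N$. Hence
\eqref{eq:avgSL}--\eqref{eq:R} hold for the constituent spins.

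We sum that inequality over the block at $z$ and multiply it by $\epsilon^2N$.
By the symmetry within blocks,
\begin{align}
\epsilon^2N\sum_j\Exp{\sigma_{(x,i)}\sigma_{(y,j)}}\to\Exp{\vphi_x\vphi_y},&&
\Exp{\sigma_{(v,i)}\sigma_{(\theta v,i)}}
 =\frac{\Exp{\vphi_v\vphi_{\theta v}}+o(1)}{\epsilon^2N^2}\to0.
\end{align}
In particular, $\mP(E)\to1$. Since $(N-1)I/(\epsilon^4N^3)\to\lambda/2$, we also
have
\begin{align}\label{eq:Rphi}
\frac1{\epsilon^2N}\sum_jR_\theta\big((u,i),(v,j)\big)\to\begin{cases}
 \beta J(u-v)&[v\notin H_\theta],\\
 \beta J(u-\theta v)+\frac\lambda2\delta_{u,v}\Exp{\vphi_u\vphi_{\theta u}}
 &[v\in H_\theta].
 \end{cases}
\end{align}
Thus \eqref{eq:avgSL} holds for the $\vphi^4$ model, with $\mP(E)$ replaced by
$1$ and $R_\theta$ replaced by the limit in \eqref{eq:Rphi}.

From here on, we treat both models together. Let $u\in\Lambda_n$ be at distance
$t-\frac12$ from the mirror of $\theta$, where $1\le t\le2n+1$. The terms of
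$\sum_vR_\theta(u,v)$ that contain no correlation add up to at most
$2\beta\sum_{y_1\ge t}J(y)$. In the other terms, either $|v-\theta v|\ge t$, or
$v$ is closer to the mirror than $u$ by at least $t/2$. By
Theorem~\ref{thm:pointwise}(i), we conclude that
$\sum_vR_\theta(u,v)\le Cw(t)$, uniformly in $M$ and $\beta<\bc$. By the same
theorem, $\mP(E)\ge\frac12$ for large $n$.

We sum \eqref{eq:avgSL} over $z\in\Lambda_M$, bound
$\sum_z\Exp{\vphi_v\vphi_z}$ by $\chi_\beta$, and let $M\to\infty$. The $2d$
mirrors then contribute equally, and we obtain
\begin{align}
\frac12\le\frac1{\chi_\beta}\sum_{z\in\Lambda_n}G_\beta(z)+2dC\sum_{t=1}^{2n+1}
 w(t)\sum_{\|y\|_\infty\le n}\Big(G_\beta(n+1-t,y)-G_\beta(n+t,y)\Big).
\end{align}
As $\beta\uparrow\bc$ with $n$ fixed, the first term on the right-hand side
tends to zero. This proves \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}(ii)]
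Let $m$ be large and even, and let $m\le n<2m$. By \eqref{eq:tube} and
\eqref{eq:w}, the terms with $t>m/2$ in \eqref{eq:flux} add up to at most
\begin{align}
w(m/2)\sum_{x\in\Lambda_n}G_{\bc}(x)\le Cm^2w(m/2)\le\frac c2.
\end{align}
The differences in \eqref{eq:flux} are nonnegative by Lemma~\ref{lmm:MMS}, so we
may extend the sum over $y$ to $\|y\|_\infty\le2m$. For $t\le m/2$, the sum over
$n$ telescopes, and \eqref{eq:sandwich} gives
\begin{align}
\sum_{n=m}^{2m-1}\Big(G_{\bc}(n+1-t,y)-G_{\bc}(n+t,y)\Big)
 \le\sum_{r=m+1-t}^{m+t-1}G_{\bc}(r,y)\le2t\,g_{\bc}(m/2).
\end{align}
Summing \eqref{eq:flux} over $n$, we arrive at
\begin{align}
\frac{cm}2\le2(4m+1)^{d-1}g_{\bc}(m/2)\sum_{t=1}^\infty t\,w(t).
\end{align}
Hence $g_{\bc}(n)\ge c'\veee{n}^{2-d}$ for all large $n$, and for all $n\ge0$ by
monotonicity. Together with \eqref{eq:sandwich} and part (i), this completes the
proof.
\end{proof}

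\end{document}
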